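\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title[Integral classes differentiated by translation invariant bases]{On the gap between integral classes differentiated by translation invariant bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is shown that a translation invariant Busemann-Feller or convex basis either differentiates $L$ or differentiates only integral classes contained in $L\ln L/\ln\ln L$. This class is attained by a basis of rectangles in every dimension $n\geq2$. Thus the alternative ``$L$ or $L\ln L$'', proved by Stokolos for two-dimensional intervals, fails for general rectangles. The exact class is also found for a basis generated by superlacunary rotations of a sequence of rectangles.

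\medskip
\noindent\textbf{Key words:} Differentiation of integrals, translation invariant basis, Orlicz class, maximal operator, entropy.

\smallskip
\noindent\textbf{2020 Mathematics Subject Classification}: 28A15, 42B25
\end{abstract}

\maketitle

\textbf{1. Definitions and notation}. Throughout, $n\geq2$. A \emph{basis} $B$ assigns to each $x\in\R^n$ a family $B(x)$ of bounded measurable sets of positive measure containing $x$, among which there are sets of arbitrarily small diameter. Put $\overline B=\bigcup_xB(x)$. The basis \emph{differentiates} $\int f$, where $f\in L=L(\R^n)$, if for almost every $x$ the means $|R|^{-1}\int_Rf$ tend to $f(x)$ as $R\in B(x)$, $\diam R\to0$. It differentiates a class if it differentiates the integral of each member of the class.

A basis $B$ is called:
\begin{enumerate}
\item[$\bullet$] \emph{translation invariant} if $B(x)=\{R+x:R\in B(0)\}$ for all $x$;
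\item[$\bullet$] \emph{convex} if all sets of $\overline B$ are convex;
\item[$\bullet$] \emph{Busemann-Feller} if $B=B_{\mathrm{BF}}$, where $B_{\mathrm{BF}}(x)=\{R\in\overline B:x\in R\}$;
\item[$\bullet$] a \emph{density} basis if it differentiates the integrals of the characteristic functions of bounded measurable sets.
\end{enumerate}

By $M_B^rf(x)$ we denote the supremum of the means of $|f|$ over the sets $R\in B(x)$ with $\diam R<r$, and $M_B=M_B^\infty$.

For a non-decreasing $\varphi:[0,\infty)\to[0,\infty)$ with $\varphi(0)=0$, the \emph{integral class} $\varphi(L)$ consists of all $f\in L$ with $\int\varphi(|f|)<\infty$. We say that $B$ \emph{differentiates exactly} $\Phi(L)$ if it differentiates $\Phi(L)$ and does not differentiate any $\varphi(L)$ with $\liminf_{t\to\infty}\varphi(t)/\Phi(t)=0$.

For $t\geq t_0=e^{e^e}$ put
$$
\psi_1(t)=\frac{\ln t}{\ln\ln t},\qquad \psi_2(t)=\frac{\ln t\,\ln\ln\ln t}{\ln\ln t},
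$$
and let $\psi_\nu(t)=\psi_\nu(t_0)$ for $t<t_0$. Put $\Phi_\nu(t)=t\psi_\nu(t)$ $(\nu=1,2)$. The functions $\psi_\nu$ are non-decreasing. Each $\Phi_\nu$ is doubling and is comparable with the convex function $\int_0^t\psi_\nu$.

Let
$$
m_j=2^j,\qquad \theta_j=2^{-m_j},\qquad \rho_1=1,\qquad \rho_{N+1}=\rho_N\theta_N^2\qquad(j,N\geq1).
$$
Denote by $R(N,j,w)$ the product of the cube $(0,\rho_{N+1})^{n-2}$ and an open planar rectangle with sides $\rho_N$ and $w\rho_N$, the first side being parallel to $(\theta_j,1)$. Let $B_1$ and $B_2$ be the Busemann-Feller bases formed by all translates of the rectangles
$$
R(N,j,\theta_j^2)\quad\text{and}\quad R(N,j,\theta_N^2)\qquad(1\leq j\leq N<\infty),
$$
respectively. We call $N$ the \emph{generation} of such a rectangle.

The letter $C$ denotes positive constants which may change from line to line.

\medskip

\textbf{2. Results}. By the theorems of Jessen, Marcinkiewicz and Zygmund and of Saks (see [1]), the basis of all two-dimensional intervals differentiates $L\ln L$ and no wider class. Stokolos [2] proved that a translation invariant thinning of this basis cannot produce an intermediate class: either the thinned basis differentiates $L$, or $L\ln L$ remains best possible. His criterion for the first case was extended to multi-dimensional intervals in [3]. This alternative underlies the question, raised for bases of intervals in [4] and [5], whether the sharp class always has the form $L\ln^kL$ with an integer $k$. For homothecy invariant bases, the differentiation of $L$ was characterized by Moriy\'on (see [1, p.206]).

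Without an invariance assumption there is no such gap. Using a method of Stokolos [6], D'Aniello, Moonens and Rosenblatt [7] obtained a basis of rectangles whose sharp class is $L\ln\ln L$.

The question therefore arises whether translation invariance by itself forces a gap next to $L$, and if so, where the gap ends. As far as we know, this was open even for bases of planar rectangles. The following two theorems answer it.

\begin{theorem}
Let $B$ be a translation invariant basis which is Busemann-Feller or convex. If $B$ differentiates a class $\varphi(L)$ with
$$
\liminf_{t\to\infty}\frac{\varphi(t)\ln\ln t}{t\ln t}=0,
$$
then $B$ differentiates $L$.
\end{theorem}

\begin{theorem}
The basis $B_1$ differentiates exactly $\Phi_1(L)=L\ln L/\ln\ln L$.
\end{theorem}

In the basis $B_2$ each generation is obtained by rotating and translating a single rectangle. Rare bases of this kind were studied in [8] and [7]. For superlacunary angles, testing on a disc, as in [7], gives only the obstruction $L\ln\ln L$. The true class is much smaller, but it is still wider than $L\ln L$.

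\begin{theorem}
The basis $B_2$ differentiates exactly
$$
\Phi_2(L)=L\ln L\,\frac{\ln\ln\ln L}{\ln\ln L}.
$$
\end{theorem}

\begin{remark}
The positive parts of Theorems 2 and 3 will be proved in the form
$$
|\{M_{B_\nu}f>\lambda\}|\leq C\int_{\R^n}\Phi_\nu(|f|/\lambda)\qquad(\lambda>0,\ \nu=1,2).\eqno(1)
$$
\end{remark}

\begin{remark}
In the Busemann-Feller case, Theorem 1 imposes no condition on the shape of the sets. Since $B_1$ is both Busemann-Feller and convex, Theorem 1 is sharp in each of its two cases.
\end{remark}

\medskip

\textbf{3. Proof of Theorem 1.} We use two known results. The first is due to Hagelstein and Parissis [9]; we quote it in the form given in [10, Theorem A]. The second is due to Oniani [10, Theorem 1].

\medskip

\textbf{Theorem A.} \emph{If $B$ is a translation invariant density basis, then for each $\lambda\in(0,1)$ there are $r,C>0$ such that $|\{M_B^r\chi_E>\lambda\}|\leq C|E|$ for all measurable $E$.}

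\medskip

\textbf{Theorem B.} \emph{If $B$ is a translation invariant convex density basis, then $B$ and $B_{\mathrm{BF}}$ differentiate the integrals of the same non-negative functions.}

\medskip

Say that a translation invariant basis $B$ has \emph{property $(\psi_\nu)$} if there is $C$ such that, for all large $t$ and all $r\in(0,1)$, some measurable function $g$ satisfies
$$
0\leq g\leq t,\qquad \int g\leq\frac{C}{\psi_\nu(t)},\qquad |\{M_B^rg>1\}\cap[0,1]^n|\geq\frac14.
$$

\begin{lemma}
If $B$ has property $(\psi_\nu)$ and $\liminf_{t\to\infty}\varphi(t)/\Phi_\nu(t)=0$, then $B$ fails to differentiate $\int f$ for some non-negative $f\in\varphi(L)$.
\end{lemma}

\begin{proof}
Given $t$, $r$ and $g$, choose sets $E^{(m)}$ with $t|E^{(m)}\cap Q|=\int_Qg$ for all dyadic cubes $Q$ of side $2^{-m}$. Then $t\chi_{E^{(m)}}\to g$ in the weak$^*$ topology of $L^\infty$, so $\liminf_mM_B^r(t\chi_{E^{(m)}})\geq M_B^rg$. By Fatou's lemma there is a set $E$ with
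$$
|E|\leq C/\Phi_\nu(t),\qquad |\{M_B^r(t\chi_E)>1\}\cap[0,1]^n|\geq1/5.
$$
Choose large numbers $t_k$ with $C\sum_k(1+t_k+\varphi(t_k))/\Phi_\nu(t_k)<1/5$. Let $E_k$ correspond to $t=t_k$ and $r=2^{-k}$. Then $f=\sup_kt_k\chi_{E_k}$ belongs to $\varphi(L)$ and vanishes outside a set of measure less than $1/5$. But the upper limit of its means is at least $1$ on a set of measure at least $1/5$. The lemma is proved.
\end{proof}

For $R,S\in\overline B$ put
$$
e(R,S)=\frac{1}{|R||S|\min(|R|,|S|)}\int_{\R^n}|R\cap(S+a)|^2\,da.
$$
This quantity is symmetric and does not change when either set is translated. Since $\int|R\cap(S+a)|\,da=|R||S|$,
$$
e(R,S)\leq\sup_a\frac{|R\cap(S+a)|}{\min(|R|,|S|)}\leq1.\eqno(2)
$$
Call $B$ \emph{scattered} if for all $r,\eta>0$ there are sets $R_1,\dots,R_N\in\overline B$ of diameter less than $r$, not necessarily distinct, such that
$$
\frac1N\sum_{j=1}^Ne(R_i,R_j)<\eta\qquad(i=1,\dots,N).\eqno(3)
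$$

\begin{lemma}
A scattered translation invariant Busemann-Feller basis has property $(\psi_1)$.
\end{lemma}

\begin{proof}
Let $t$ be large, $r<1$ and $k=\lfloor\psi_1(t)\rfloor$. Write $p_s=e^{-1}\sum_{i\geq s}1/i!$. Then
$$
p_k\leq p_{k-1}/k,\qquad 2/p_{k-1}\leq2e(k-1)!\leq k^k\leq t.
$$
Take $R_1,\dots,R_N$ satisfying (3) with $\eta=p_{k-1}^2/400$. Let $\Pi$ be the Poisson process of sets $R_i+a$ in which, for each $i$, the points $a$ have intensity $1/(N|R_i|)$. The number $G(x)$ of sets of $\Pi$ containing $x$ has the Poisson distribution with mean $1$. Put $E_s=\{G\geq s\}$, so that $\bP(x\in E_s)=p_s$.

Let $\gamma(x,y)$ be the expected number of sets of $\Pi$ containing both $x$ and $y$. The numbers of sets containing $x$ but not $y$, and $y$ but not $x$, are independent. Hence $\bP(x,y\in E_s)\leq p_s^2+\gamma(x,y)$. Consequently, for a fixed translate $R$ of $R_i$, the variable $|E_{k-1}\cap R|/|R|$ has mean $p_{k-1}$ and variance at most
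$$
\frac1{|R|^2}\int_R\int_R\gamma=\frac1N\sum_j\frac{\int|R\cap(R_j+a)|^2\,da}{|R|^2|R_j|}<\eta.
$$
By Chebyshev's inequality it is at most $p_{k-1}/2$ with probability at most $1/100$.

If $R$ is added to $\Pi$, the new set $E_k\cap R$ is the old set $E_{k-1}\cap R$. We apply Mecke's formula [11, Theorem 4.1]. It shows that the expected number of sets $R\in\Pi$ with $x\in R$ and $|E_k\cap R|\leq p_{k-1}|R|/2$ is at most $1/100$. Therefore the function $g=(2/p_{k-1})\chi_{E_k\cap[-1,2]^n}$ satisfies
$$
\bP(M_B^rg(x)>1)\geq1-e^{-1}-1/100>1/2\qquad(x\in[0,1]^n).
$$
It follows that $|\{M_B^rg>1\}\cap[0,1]^n|\geq1/4$ with probability at least $1/4$. Also $\bE\int g\leq2\cdot3^n/k$, so $\int g\leq10\cdot3^n/k$ with probability at least $4/5$. Some realization has both properties. The lemma is proved.
\end{proof}

In the next proof we compose a halo with the halo for the reflected basis, a device used for convex bases in [10, Lemma 8]. We also use Ruzsa's covering argument (see [12]).

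\begin{lemma}
A translation invariant Busemann-Feller density basis $B$ which is not scattered differentiates $L$.
\end{lemma}

\begin{proof}
Choose $r$ and $\eta\in(0,1)$ for which (3) is impossible, and put $\lambda=\eta/5$. Decreasing $r$, we may assume that Theorem A holds with these $\lambda$ and $r$. Below we consider only sets of $\overline B$ of diameter less than $r$. Each of them satisfies $e(R,R)\geq\eta$. Moreover, among any $N>2/\eta$ of them there are two with $e(R,S)\geq\eta/2$.

Put $\cH(E)=\{M_B^r\chi_E>\lambda\}$ and $\cH^-(E)=-\cH(-E)$. Both sets are open and have measure at most $C|E|$.

Fix $R$, and consider the open symmetric set $P=\{a:|R\cap(R+a)|>\lambda|R|\}$. From
$$
\eta|R|^3\leq\int|R\cap(R+a)|^2\,da\leq\lambda|R|^3+|P||R|^2
$$
we get $|P|\geq\eta|R|/2$. Let $P_0=\{0\}$ and $P_{k+1}=P_k+P$. Then $R+P_{k+1}\subset\cH(R+P_k)$, so $|R+P_k|\leq C^k|R|$.

Take a maximal set $F\subset R$ for which the sets $x+P$ $(x\in F)$ are disjoint. It has at most $|R+P|/|P|\leq C$ points, and $R\subset F+P_2$. Hence
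$$
R+R-R\subset W:=R+P_4+F-F,\qquad |W|\leq C|R|.
$$
Put $R^*=\cH(\cH^-(W))$, so that $|R^*|\leq C|R|$.

Call $R$ and $S$ \emph{linked} if they intersect and $e(R,S)\geq\eta/2$. We claim that if they are linked and $|S|\leq2|R|$, then $S\subset R^*$. By (2), there is a set $S'\subset S$ which lies in a translate of $R$ and has $|S'|>\lambda|S|$. Take $z\in R\cap S$. For $s\in S'$ the set $z+s-S$ contains $s$, and its part $z+s-S'$ lies in $R+R-R$. Thus $S'\subset\cH^-(W)$, and so $S\subset\cH(S')\subset R^*$.

Now let $f\in L$, and consider the sets on which the mean of $|f|$ exceeds $1$. Divide them into groups according to the condition $2^{-k-1}\|f\|_1<|R|\leq2^{-k}\|f\|_1$. For $k=0,1,\dots$ in turn, select a maximal subfamily of the $k$th group such that no two distinct sets selected so far are linked.

Every point lies in at most $2/\eta$ selected sets; in particular, these sets form a countable family. Every set $S$ under consideration is linked with a selected $R$ such that $|S|\leq2|R|$. Summing over the selected sets, we obtain
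$$
|\{M_B^rf>1\}|\leq\sum|R^*|\leq C\sum\int_R|f|\leq C\|f\|_1.
$$
Since continuous functions are dense in $L$, the lemma follows.
\end{proof}

Let $B$ satisfy the hypotheses of Theorem 1. Then $B$ is a density basis, because $\varphi(L)$ contains the characteristic functions of bounded measurable sets. Splitting functions into positive and negative parts and using Theorem B, we may assume that $B$ is Busemann-Feller. By Lemmas 1 and 2 it is not scattered, and by Lemma 3 it differentiates $L$. The theorem is proved.

\medskip

\textbf{4. Estimates of projections.} For $f\geq0$ on $\R^2$, let $H_hf(x,y)$ be the mean of $f(\cdot,y)$ over $[x-h/2,x+h/2]$. Put
$$
\pi_jf(z)=\int f(z+\theta_jy,y)\,dy,\qquad
F_jf(z)=\frac1{\theta_j}\iint_{|x-z|\leq3\theta_j}f(x,y)\,dx\,dy,
$$
$$
P_j^1=\pi_jH_{4\theta_j^2},\qquad P_j^2=\pi_j,\qquad \gamma_1(c)=\frac1c,\qquad\gamma_2(c)=\frac{\ln c}c.
$$
The aim of this section is the following lemma. All constants in the section are absolute.

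\begin{lemma}
Let $f$ be a probability density supported in $[0,1]^2$, with $f\leq e^D$ and $D\geq1$. Then for $c\geq2$ and $\nu=1,2$,
$$
\sum_{j\geq1}\int_{\{P_j^\nu f>e^cF_jf\}}P_j^\nu f\leq CD\gamma_\nu(c).
$$
\end{lemma}

We use three standard facts about the relative entropy $\mathcal D(p\|q)=\int p\ln(p/q)$ of probability densities (see [13]). It does not increase on passing to images under a measurable map. It satisfies Pinsker's inequality $\|p-q\|_1^2\leq2\mathcal D(p\|q)$. Finally, since $p\ln(p/q)-p+q\geq0$, it is at least $(c-1)\int_{\{p>e^cq\}}p$.

Let $(X,Y)$ have density $f$. Let $\eps_i,\eps_i'$ $(i\geq1)$ be uniformly distributed on $\{-\frac12,\frac12\}$, independent of each other and of $(X,Y)$. For $k,l\geq0$ put
$$
X_k=X+\sum_{i>k}2^{-i}\eps_i,\qquad Y_l=Y+\sum_{i>l}2^{-i}\eps_i'.
$$
The pair $(X_k,Y)$ has density $f_k=H_{2^{-k}}f$. Put $h_k=\int f_k\ln f_k$. Since $f_k\leq e^D$ and its support has area at most $2$, we have $-\ln2\leq h_k\leq D$.

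If $k\leq k'$ and $\zeta=X_k-X_{k'}$, then $f_k=\bE f_{k'}(\cdot-\zeta,\cdot)$. Hence
$$
h_{k'}-h_k=\bE\,\mathcal D\big(f_{k'}(\cdot-\zeta,\cdot)\,\|\,f_k\big)\geq0.\eqno(4)
$$
This number is the mutual information of $\zeta$ and $(X_k,Y)$.

\begin{proof}[Proof of Lemma 4 for $\nu=1$]
Apply (4) with $k=m_j$ and $k'=2m_j-2$, and pass to images under $(x,y)\mapsto x-\theta_jy$. We have $\pi_jf_{k'}=P_j^1f$. Since $|\zeta|\leq\theta_j/2$, we also have $\pi_jf_k(z+\zeta)\leq F_jf(z)$. Therefore
$$
(c-1)\int_{\{P_j^1f>e^cF_jf\}}P_j^1f\leq h_{2m_j-2}-h_{m_j}\leq h_{m_{j+1}}-h_{m_j}.
$$
It remains to sum over $j$.
\end{proof}

For $\nu=2$, different projections involve the same fine scales, and we need a two-parameter argument. The $\sigma$-algebras
$$
\cF_{k,l}=\sigma(X_k,\,Y_l,\,\eps_1,\dots,\eps_k,\,\eps_1',\dots,\eps_l')
$$
increase in each index. Put $\xi_k=2\eps_{k+1}+\eps_{k+2}$ and $\xi_l'=2\eps_{l+1}'+\eps_{l+2}'$. These variables are uniform on $\{\pm\frac12,\pm\frac32\}$. For $p\in\{-1,0,1\}$ let
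$$
\alpha_{k,p}=\chi_{\{\xi_k=p+1/2\}}-\chi_{\{\xi_k=p-1/2\}},
$$
and define $\alpha_{l,p}'$ in the same way from $\xi_l'$. Put
$$
U_k=\max_p\sup_l\big(\bE[\alpha_{k,p}|\cF_{k,l}]\big)^2,\qquad
U_l'=\max_p\sup_k\big(\bE[\alpha_{l,p}'|\cF_{k,l}]\big)^2,
$$
$$
q_{k,l}=\max_{p,p'}\big|\bE[\alpha_{k,p}\alpha_{l,p'}'|\cF_{k,l}]\big|,\qquad
Q_j=\sum_{l\geq0}q_{l+m_j,l}^2.
$$
The variables $U_k$, $U_l'$ and $q_{k,l}$ take values in $[0,1]$. Finally, let $\omega(s)=\min(s,\sqrt{cs})$. This function is increasing and subadditive.

\begin{lemma}
There are $V_{k,l}\geq0$ such that $q_{k,l}^2\leq2U_kU_l'+2V_{k,l}$ and
$$
\bE\Big(\sum_kU_k+\sum_lU_l'+\sum_{k,l}V_{k,l}\Big)\leq CD.
$$
\end{lemma}

\begin{proof}
Fix $k$ and $p$. The sequence $u_l=\bE[\alpha_{k,p}|\cF_{k,l}]$ is a martingale. The variables $\eps_1,\dots,\eps_k$ and all the $\eps_i'$ are jointly independent of $(X_k,Y,\xi_k)$. Hence Pinsker's inequality and (4) give
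$$
\bE u_l^2\leq\bE\big(\bE[\alpha_{k,p}|X_k,Y]\big)^2\leq2(h_{k+2}-h_k).
$$
By Doob's inequality and the orthogonality of martingale differences,
$$
\bE\sup_lu_l^2+\sum_l\bE(u_{l+2}-u_l)^2\leq C(h_{k+2}-h_k).
$$
Let $V_{k,l}$ be the sum over $p$ of $\bE[(u_{l+2}-u_l)^2|\cF_{k,l}]$. Summing over $k$ and $p$ gives the required bounds for $U_k$ and $V_{k,l}$. The bound for $U_l'$ follows by symmetry.

Since $\alpha_{l,p'}'$ is $\cF_{k,l+2}$-measurable,
$$
\bE[\alpha_{k,p}\alpha_{l,p'}'|\cF_{k,l}]=u_l\,\bE[\alpha_{l,p'}'|\cF_{k,l}]+\bE[(u_{l+2}-u_l)\alpha_{l,p'}'|\cF_{k,l}].
$$
This implies the estimate for $q_{k,l}$. The lemma is proved.
\end{proof}

The next lemma is a weighted analogue of the edge-isoperimetric inequality for the discrete cube.

\begin{lemma}
Let $0\leq w_k\leq1$ $(k\in\mathbb Z)$, $W=\sum_kw_k<\infty$ and $s_j=\sum_kw_kw_{k+m_j}$. Then $\sum_j\omega(s_j)\leq CW\ln c$.
\end{lemma}

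\begin{proof}
We have $\omega(s)\leq\sum_{i\geq0}2^{1-i}\min(s,4^ic)$. So it suffices to prove that $\sum_j\min(s_j,c)\leq CW\ln c$ for every $c\geq2$. We may restrict $j$ to one residue class modulo $3$, in which consecutive numbers $m_j$ have ratio $8$.

Put $n_j(k)=\sum_{|i-k|\leq m_j/4}w_i$. If $|k-k'|=m_j$, then
$$
n_{j+3}(k)\geq n_j(k)+n_j(k').\eqno(5)
$$
Call $j$ \emph{heavy} if $n_j(k)>c$ and $n_j(k')>c$ for some such pair $k,k'$.

Mark an integer $k$ if the interval $(\sum_{i<k}w_i,\sum_{i\leq k}w_i]$ contains a multiple of $c$. There are at most $W/c$ marked integers, and every interval of weight greater than $c$ contains one of them. For each heavy $j$, join by an edge two marked integers whose distance lies in $[m_j/2,3m_j/2]$. These edges form a forest. Indeed, if $j$ were the largest index in a cycle, its edge would have length at least $m_j/2$, while the other edges would have total length at most $3m_j/14$. Thus there are at most $W/c$ heavy indices, and they contribute at most $W$.

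For the remaining $j$, assign each pair at distance $m_j$ to an endpoint $k$ with $n_j(k)\leq\min(c,n_j(k'))$, where $k'$ is the other endpoint. By (5),
$$
\ln\frac{1+n_{j+3}(k)}{1+n_j(k)}\geq\ln\Big(1+\frac{n_j(k')}{1+n_j(k')}\Big)\geq\ln\Big(1+\frac{w_{k'}}2\Big)\geq\frac{w_{k'}}3.
$$
Fix $k$, and take any finite set of indices $j$ for which a pair is assigned to $k$. If the largest index is omitted, the left-hand sides add up to at most $\ln(1+c)$. For each $j$ at most two pairs are assigned to $k$. So the sum of $w_{k'}$ over all pairs assigned to $k$ is at most $6\ln(1+c)+2$. Multiplying by $w_k$ and summing over $k$ proves the lemma.
\end{proof}

\begin{lemma}
For every $j$,
$$
\int_{\{\pi_jf>e^cF_jf\}}\pi_jf\leq\frac Cc\,\bE\big(U_{m_j}+\omega(Q_j)\big).
$$
\end{lemma}

\begin{proof}
Write $m=m_j$, $\theta=\theta_j$ and $g=\pi_jf$. Then $Z=X-\theta Y$ has density $g$. Put
$$
Z_l=X_{l+m}-\theta Y_l=Z+\theta\sum_{i>l}2^{-i}(\eps_{i+m}-\eps_i').
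$$
Its density $g_l$ is the convolution of $g$ with the triangular kernel supported in $[-\theta2^{-l},\theta2^{-l}]$. Hence, almost surely,
$$
g_l(Z_l)>0,\qquad g_0(Z_0)\leq F_jf(Z),\qquad g_l(Z_l)\to g(Z).\eqno(6)
$$
The last relation holds whenever $Z$ is a Lebesgue point of $g$. The $\sigma$-algebras
$$
\cG_l=\sigma(Z_l,\,\eps_1,\dots,\eps_{l+m},\,\eps_1',\dots,\eps_l')
$$
increase, and $\cG_l\subset\cF_{l+m,l}$.

We first study one step of the sequence $(Z_l)$. Fix $l$ and put
$$
v_i=\frac{g_{l+2}(Z_l-\theta2^{-l-2}i)}{g_l(Z_l)}\qquad(|i|\leq3).
$$
By Bayes' formula, given $\cG_l$, the pair $(\xi_{l+m},\xi_l')$ takes each of its $16$ values $(\xi,\xi')$ with probability $v_{\xi-\xi'}/16$. Consequently $\sum_i(4-|i|)v_i=16$, and
$$
16\,\bE[\alpha_{l+m,p}\alpha_{l,p'}'|\cG_l]=2v_{p-p'}-v_{p-p'-1}-v_{p-p'+1},
$$
$$
16\,\bE[\alpha_{l+m,0}|\cG_l]=v_2-v_{-2}.
$$
Put $\kappa_l=\frac1{16}\max_{|i|\leq2}|v_{i-1}-2v_i+v_{i+1}|$ and $b_l=(v_2-v_{-2})/4$. Then
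$$
\kappa_l\leq\bE[q_{l+m,l}|\cG_l]\leq1,\qquad b_l^2\leq16\,\bE[U_{l+m}|\cG_l].\eqno(7)
$$
The vector $d_i=v_i-1-b_li$ satisfies $\sum_i(4-|i|)d_i=0$ and $d_2=d_{-2}$. Such a vector is determined linearly by its second differences. Therefore
$$
v_i=1+b_li+O(\kappa_l).\eqno(8)
$$

Let $\mu_0=1/2$ and $\mu_{\pm1}=1/4$. Given $\cG_l$, the variable $\eps_{l+m+1}-\eps_{l+1}'$ takes the value $s\in\{-1,0,1\}$ with probability $\mu_sr_s$, where
$$
r_s=\tfrac14(v_{2s-1}+2v_{2s}+v_{2s+1})=1+2b_ls+O(\kappa_l).
$$
In that case the ratio $\Lambda_l=g_{l+1}(Z_{l+1})/g_l(Z_l)$ equals $r_s$. Put $a_l=\max_s|r_s-1|$. Then $a_l\leq3$ and $a_l=2|b_l|+O(\kappa_l)$. Since $\sum_s\mu_sr_s=1$,
$$
\bE[\Lambda_l-1|\cG_l]=\sum_s\mu_s(r_s-1)^2\leq a_l^2,\qquad \bE[\Lambda_l^{-1}|\cG_l]\leq1.\eqno(9)
$$

We claim that
$$
\bE[a_{l+1}^2|\cG_l]\leq\tfrac12a_l^2+C\kappa_l^2.\eqno(10)
$$
As $a_{l+1}\leq3$, we may assume that $\kappa_l$ is less than a small absolute constant. From $v_{\pm3}\geq0$ and (8) we get $|b_l|\leq1/3+O(\kappa_l)$. So all the $r_s$ are positive, and
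$$
\sum_s\frac{\mu_s}{r_s}=\frac12+\frac1{2(1-4b_l^2)}+O(\kappa_l)\leq\frac75+O(\kappa_l)\leq\frac32.
$$
After the outcome $s$, the three ratios of the next step are $v_{2s+s'}/r_s$ with $s'\in\{-1,0,1\}$. By (8), $a_{l+1}\leq(|b_l|+C\kappa_l)/r_s$. Thus $\bE[a_{l+1}^2|\cG_l]\leq\frac32(a_l/2+C\kappa_l)^2$, which gives (10).

Now fix $N\geq1$. Let $\tau$ be the first $l\leq N$ with $\sum_{i<l}\kappa_i^2>c$, and let $\tau=N$ if there is no such $l$. Put
$$
K=\sum_{l<\tau}\kappa_l^2,\qquad S=\sum_{l<\tau}a_l^2,\qquad
\Lambda=\prod_{l<\tau}\Lambda_l=\frac{g_\tau(Z_\tau)}{g_0(Z_0)}.
$$
Then $\{l<\tau\}\in\cG_l$, $\kappa_0^2\leq K\leq2c$ and $\bP(\tau<N)\leq\bE K/c$. Summing (10) gives $\bE S\leq\bE a_0^2+\frac12\bE S+C\,\bE K$. Hence, by (7),
$$
\bE S\leq C\,\bE(U_m+K).
$$
By (9) and the inequality $\ln u\leq u-1$, we have $\bE(\ln\Lambda+\Lambda^{-1}-1)\leq\bE S$. The variable under this expectation is non-negative, and it exceeds $c-1$ when $\Lambda>e^c$. Using (6), we conclude that
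$$
\bP\big(g_N(Z_N)>e^cF_jf(Z)\big)\leq\bP(\tau<N)+\bP(\Lambda>e^c)\leq\frac Cc\,\bE(U_m+K).
$$

Finally, by (7) and the bound $K\leq2c$,
$$
\bE K\leq\bE\sum_{l<\tau}\kappa_lq_{l+m,l}\leq\bE\sqrt{KQ_j}\leq\tfrac12\bE K+2\,\bE\omega(Q_j).
$$
The last step is checked separately for $Q_j\leq c$ and for $Q_j>c$. Thus $\bE K\leq4\,\bE\omega(Q_j)$. It remains to let $N\to\infty$ and to use (6) and Fatou's lemma. The lemma is proved.
\end{proof}

\begin{proof}[Proof of Lemma 4 for $\nu=2$]
Apply Lemma 6 to $w_k=\max(U_k,U_k')$, with $w_k=0$ for $k<0$. The pairs $(l+m_j,l)$ are all distinct, so Lemma 5 gives $\sum_j\bE\omega(Q_j)\leq CD\ln c$. It also gives $\sum_j\bE U_{m_j}\leq CD$. Summing the estimate of Lemma 7 over $j$ completes the proof.
\end{proof}

\medskip

\textbf{5. Proof of Theorems 2 and 3.} For $f\geq0$ on $\R^2$ put
$$
A_jf(x,y)=\int_{-2}^2f(x+\theta_js,y+s)\,ds,
$$
$$
T_1f=\sup_jA_jH_{4\theta_j^2}f,\qquad T_2f=\sup_jA_jf.
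$$

\begin{lemma}
For $\nu=1,2$ and $\lambda>0$ we have $|\{T_\nu f>\lambda\}|\leq C\int\Phi_\nu(f/\lambda)$.
\end{lemma}

\begin{proof}
We omit the index $\nu$. First let $f$ be supported in $[0,1]^2$, with $\int\Phi(f)\leq1$. For $k\geq100$ put
$$
f^{(k)}=f\chi_{\{e^{k-1}<f\leq e^k\}},\qquad \beta_k=\int f^{(k)}\leq1,\qquad c_k=\tfrac12\ln k.
$$
Since $\sqrt k+k\gamma(c_k)\leq C\psi(e^{k-1})$, we have $\sum_k\beta_k(\sqrt k+k\gamma(c_k))\leq C$.

For each $k$ with $\beta_k>0$, apply Lemma 4 to $f^{(k)}/\beta_k$, with $c=c_k$ and $D=k+\ln(1/\beta_k)$. Note that $\beta_k\ln(1/\beta_k)\leq k(\beta_k+e^{-k})$. We obtain functions $G_{j,k}\geq0$ such that
$$
P_jf^{(k)}\leq\sqrt k\,F_jf^{(k)}+G_{j,k},\qquad
\sum_j\|G_{j,k}\|_1\leq C(\beta_k+e^{-k})k\gamma(c_k).
$$
Put $W(x)=\sum_k\sqrt k\int f^{(k)}(x,y)\,dy$. Then $\|W\|_1+\sum_{j,k}\|G_{j,k}\|_1\leq C$.

The function $Tf$ vanishes for $|y|>3$. For $|y|\leq3$,
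$$
Tf(x,y)\leq\sup_jP_jf(x-\theta_jy)\leq e^{99}+12\,\mathcal MW(x)+\sum_{j,k}G_{j,k}(x-\theta_jy),
$$
where $\mathcal M$ is the Hardy-Littlewood operator on $\R$. Hence there is an absolute constant $\lambda_0$ such that
$$
|\{Tf>\lambda_0\}|<1/16.\eqno(11)
$$

Next we use Stein's method of random translations [14]. Let $f$ be supported in $[0,1/2]^2$, and put $\Omega=\{Tf>\lambda_0\}$. We claim that $|\Omega|\leq C\int\Phi(f)$. Since $\Omega$ lies in a fixed bounded set, we may assume that $\int\Phi(f)\leq1$, and then that $0<|\Omega|<1/16$.

Let $m=\lfloor1/(4|\Omega|)\rfloor$, and choose $a_1,\dots,a_m$ independently and uniformly in $[0,1/2]^2$. The function $p(z)=\bP(z\in\Omega+a_1)$ satisfies $p\leq1/m$ and $\int p=|\Omega|$. Hence
$$
\bE\Big|\bigcup_i(\Omega+a_i)\Big|=\int\big(1-(1-p)^m\big)\geq\frac{m|\Omega|}2\geq\frac1{16}.
$$
So for some choice of the $a_i$ the function $\widetilde f=\max_if(\cdot-a_i)$ violates (11). Therefore $m\int\Phi(f)\geq\int\Phi(\widetilde f)>1$, which proves the claim.

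For a general $f$, split the plane into squares of side $1/2$. At each point only boundedly many of these squares contribute to $Tf$. The lemma now follows from the claim, homogeneity and the doubling property of $\Phi$.
\end{proof}

\begin{lemma}
The estimate $(1)$ holds.
\end{lemma}

\begin{proof}
Let $f\geq0$, and let $M_N$ be the part of $M_{B_\nu}$ corresponding to generation $N$. Consider a planar rectangle with sides $1$ and $w\leq\theta_j^2$, the first parallel to $(\theta_j,1)$. The mean of $f$ over it is at most the value of $4A_jH_{4w}f$ at any of its points. Rescaling Lemma 8, we therefore get
$$
|\{M_Nf>1\}|\leq C\int\Phi_\nu(f)\eqno(12)
$$
uniformly in $N$. For $\nu=2$ we apply Lemma 8 to $H_{4\theta_N^2}f$ and use Jensen's inequality. For $n>2$ we first average over a cube of side $2\rho_{N+1}$ in the other $n-2$ variables, and then use Jensen's inequality and Fubini's theorem.

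Take the Calder\'on-Zygmund cubes of $f$ at height $1$. Let $\Omega$ be the union of their concentric dilates with coefficient $2\sqrt n+1$, so that $|\Omega|\leq C\|f\|_1$. Let $f^N$ be the restriction of $f$ to the cubes with side in $(\rho_{N+1},\rho_N]$.

Suppose that a rectangle $R$ of generation $N$ contains a point outside $\Omega$. Then $R$ meets no cube with side greater than $\rho_N$. All sides of $R$ are at least $\rho_{N+1}$. Hence the cubes with side at most $\rho_{N+1}$ which meet $R$ lie in a fixed dilate of $R$, and the integral of $f$ over them is at most $C|R|$. Thus
$$
M_{B_\nu}f\leq C+\sup_NM_Nf^N\quad\text{outside }\Omega.
$$
The functions $f^N$ have disjoint supports, so (12) gives $|\{M_{B_\nu}f>C+1\}|\leq C\int\Phi_\nu(f)$. By homogeneity and doubling this implies (1). The lemma is proved.
\end{proof}

The sets in the next lemma are variants of the product sets used in [2].

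\begin{lemma}
The basis $B_2$ has property $(\psi_2)$.
\end{lemma}

\begin{proof}
For large $t$ put
$$
k=\lfloor\ln\ln\ln t\rfloor,\quad b=\Big\lfloor\frac{\ln t}{7\ln\ln t}\Big\rfloor,\quad K=bk,\quad d=2^{k-1},\quad\delta=K^{-1/d}.
$$
Then $K$ is comparable with $\psi_2(t)$, and $K^{6b}\leq t^{6/7}$. Also $\delta\leq1/(2d)$, since $d\ln(2d)=o(\ln\ln t)$.

Let $j_0$ be a large integer. Take $b$ disjoint blocks $J$, each consisting of $k$ even integers greater than $j_0$. To each block attach an even integer $i(J)$, these integers being distinct and greater than all members of the blocks. For $S\subset J$ put
$$
\lambda_{J,S}=\theta_{i(J)}^{-1}\prod_{i\in S}\theta_i^{-1},\qquad
u_{J,S}=\lambda_{J,S}\,x\bmod1,\qquad v_{J,S}=\lambda_{J,S}\,y\bmod1.
$$
Let $E$ be the set where all $u_{J,S}$ lie in $[0,\delta^2]$ and all $v_{J,S}$ lie in $[0,\delta]$. For $j\in J$, let $V_j$ be the set where
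$$
v_{J,S\setminus\{j\}}-u_{J,S}\in[0,\delta-\delta^2]\pmod1
$$
for all the $d$ sets $S\subset J$ containing $j$. These sets are $\mathbb Z^2$-periodic, and we measure them in $[0,1]^2$.

Each $V_j$ is invariant under translations along $(\theta_j,1)$. Hence the Fourier spectra of different functions $\chi_{V_j}$ meet only at the origin, and $|V_i\cap V_j|=|V_i||V_j|$ for $i\neq j$.

Along the direction $(\theta_j,1)$, the variables $u_{J,S}$ and $v_{J,S}$ move with speeds $\theta_j\lambda_{J,S}$ and $\lambda_{J,S}$. All these speeds are positive integer powers of $2^{m_{j_0}}$. For even $i$ the numbers $m_i$ are powers of $4$, so their sums with coefficients $-1,0,1$ are distinct. Thus the only coincidences among the speeds are the $d$ equalities $\theta_j\lambda_{J,S}=\lambda_{J,S\setminus\{j\}}$ with $j\in S\subset J$.

Let $j_0\to\infty$ with $t$ fixed. Every fixed non-trivial integer combination of distinct speeds tends to infinity in absolute value. By Weyl's criterion,
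$$
|E|\to\delta^{6db}=K^{-6b},\qquad K|V_j|\to(1-\delta)^d\in[1/2,1].
$$
On $V_j$, the $d$ conditions imposed on the variables $v_{J,S\setminus\{j\}}$ in the definition of $E$ follow from those imposed on the variables $u_{J,S}$. All the remaining variables have distinct speeds. Consider the unit segments in $V_j$ parallel to $(\theta_j,1)$. By Weyl's criterion again, the proportion of $E$ in such a segment tends to $\delta^{-d}K^{-6b}=K^{1-6b}$, uniformly in the segment.

Fix $j_0$ so large that this proportion is always at least $K^{1-6b}/2$, that $|E|\leq2K^{-6b}$, and that
$$
\Big|\bigcup_jV_j\Big|\geq\sum_j|V_j|-\frac12\Big(\sum_j|V_j|\Big)^2>\frac13.
$$
Put $g_0=4K^{6b-1}\chi_E$. Then $g_0\leq t$, and the mean of $g_0$ over $[0,1]^2$ is at most $8/K$.

For all large $N$, the points whose $\theta_N^2$-neighbourhood lies in one of the sets $V_j$ form a set of measure greater than $1/4$. Each such point is the centre of a rectangle with sides $1$ and $\theta_N^2$, parallel to $(\theta_j,1)$ with $j\leq N$, on which the mean of $g_0$ is at least $2$. Since $1/\rho_N$ is an integer, the function
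$$
g(x)=g_0(x_1/\rho_N,x_2/\rho_N)\,\chi_{[-1,2]^n}(x)
$$
has the required properties once $\sqrt n\rho_N<r$. Here $x_1,x_2$ are the coordinates in the plane of the rectangles. The lemma is proved.
\end{proof}

Continuous functions with compact support are dense in $\Phi_\nu(L)$. So Lemma 9 implies, in the usual way, that $B_\nu$ differentiates $\Phi_\nu(L)$. Together with Lemmas 10 and 1 this proves Theorem 3.

For Theorem 2, let $R_j=R(N,j,\theta_j^2)$. If $i<j$, the sine of the angle between the long sides of $R_i$ and $R_j$ is at least $\theta_i/2$. Hence $|R_i\cap(R_j+a)|\leq2\theta_i|R_j|$ for all $a$, and (2) gives $e(R_i,R_j)\leq2\theta_i$. Taking the rectangles with $N/2<j\leq N$ and letting $N\to\infty$, we see that $B_1$ is scattered. Lemmas 2 and 1 complete the proof of Theorem 2.

\medskip

\textbf{6. Some applications.}

\smallskip

\textbf{I}. By Theorem 1, a translation invariant Busemann-Feller or convex basis which differentiates $L(\ln^+L)^\alpha$ for some $\alpha\in(0,1)$ differentiates $L$. So the exclusion of the exponents $0<\alpha<1$, known for intervals from [2], holds for all these bases. By Theorem 2, the stronger statement that no class lies between $L$ and $L\ln L$ is false for them.

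\smallskip

\textbf{II}. A basis of rectangles whose sharp class is $L\ln\ln L$, such as the one in [7], cannot be translation invariant. Indeed, it would then differentiate $L$ by Theorem 1.

\smallskip

\textbf{III}. Consider the maximal operator over segments of unit length with the slopes $2^{-2^j}$. Lemma 8 shows that it satisfies the weak type estimate with $\Phi_2$. The functions $g_0$ from Lemma 10, restricted to $[-1,2]^2$, show that $\Phi_2$ cannot be replaced by any $\varphi=o(\Phi_2)$.

\end{document}
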